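\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\bM{\mathbf M}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cT{\mathcal T}
\newcommand\mf{\mathfrak}
\newcommand\pa{\partial}
\newcommand\db{\overline{\partial}}
\newcommand\Id{\operatorname{Id}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title{A short proof of the Vafa--Witten conjecture for quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

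\begin{abstract}
Dimakis and Rochon proved the Vafa--Witten conjecture on the $L^2$-harmonic forms of Nakajima quiver varieties with properly generic parameters. We give a short proof that uses no compactification and no pseudodifferential operators. It rests on a spectral gap for the Witten deformation by the squared norm, as the deformation parameter tends to zero. The argument covers all generic parameters, and more generally every hyperk\"ahler quotient of a quaternionic vector space by a compact group acting freely on the level set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cH^k(M)$ be the space of $L^2$-harmonic $k$-forms on a complete oriented Riemannian manifold $M$. The natural map from compactly supported to ordinary de Rham cohomology factors as
\begin{equation}\label{factor}
H^k_c(M)\longrightarrow \cH^k(M)\longrightarrow H^k(M),
\end{equation}
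so its image gives a topological lower bound for $\cH^k(M)$ \cite{Anderson,SS}. Guided by $S$-duality, Vafa and Witten \cite{VW} predicted that on a smooth quiver variety $\mf M_\zeta$ of Nakajima \cite{Nak94}, the $L^2$-harmonic forms are exactly the cohomology in middle degree. In view of \cite[Corollary~11.2]{Nak98}, the conjecture is often stated as
\begin{equation}\label{VW}
\cH^*(\mf M_\zeta)\cong\Im[H^*_c(\mf M_\zeta)\to H^*(\mf M_\zeta)].
\end{equation}

Building on Gromov \cite{Gromov} and Jost--Zuo \cite{JZ}, Hitchin \cite{Hitchin} obtained the vanishing outside middle degree whenever one of the K\"ahler forms has a primitive of linear growth. In middle degree, progress came from describing the metric at infinity. Gravitational instantons are treated in \cite{HHM}. The reduced Hilbert scheme of points in the plane was treated by Carron \cite{Carron1,Carron2} for three points, and by Kottke and Rochon \cite{KR2} in general. Dimakis and Rochon \cite{DR} then proved \eqref{VW} for every quiver, under a strengthening of Nakajima's genericity condition which they call proper genericity. Rochon \cite{Rochon} adapted their method to toric hyperk\"ahler manifolds.

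The proof in \cite{DR} has four parts. It constructs a compactification with fibered corners for which the metric is quasi-asymptotically conical (QAC). It extends the vanishing theorem of Galicki and Salamon \cite{GS} to singular $3$-Sasakian spaces. It deduces the decay of harmonic forms from the pseudodifferential calculus of \cite{KR1}, by induction on the depth. Finally, it applies the computation of weighted $L^2$-cohomology in \cite{KR2}. Here we prove the conjecture, in both formulations, without any of these steps.

\begin{theorem}\label{main}
Let $M=\mf M_\zeta$ be a quiver variety, reduced or not, of real dimension $4n$, with $\zeta$ generic. Then $\cH^k(M)=0$ for $k\ne 2n$, and both maps in \eqref{factor} are isomorphisms for $k=2n$. In particular, \eqref{VW} holds.
\end{theorem}

Properly generic parameters are generic by definition, so this contains \cite[Theorem~1.1]{DR}. The quiver is used only to see that the gauge group acts freely, and what we actually prove is the following.

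\begin{theorem}\label{general}
The conclusions of Theorem~\ref{main} hold for every hyperk\"ahler quotient $M=\mu^{-1}(\zeta)/G$ of a finite-dimensional quaternionic Hermitian vector space by a compact group $G$ that acts linearly, and freely on $\mu^{-1}(\zeta)$.
\end{theorem}

Our strategy is to deform $d$ as in Witten \cite{Witten}, using the function $\phi=\frac12|x|^2$, and to let the parameter $t$ tend to zero. Write the Hessian of $\phi$ on $M$ as $\Id+S$. On forms of degree $2n-1$, the Witten Laplacian is
\[
\bigl(\Delta+t^2|d\phi|^2\bigr)-2t+2t\widehat S,
\]
where $\widehat S$ is the derivation induced by $S$. A Bochner--Kodaira identity bounds the term in parentheses below by $4t$. The tensor $S$ need not decay at infinity, and the main point is that it is nevertheless negligible on forms of small energy. The reason is that $S$ is built from three closed $2$-forms which the gradient flow of $\phi$ preserves, up to differentials of bounded forms. The norm of the cup product with such a form is therefore unchanged by the flow. But the flow expands the metric on average, so this norm must be zero. The Witten Laplacian is thus at least $t$ for small $t$, and one integration by parts shows that an exact $L^2$-harmonic form vanishes.

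Several ingredients have precedents. On a hyperk\"ahler cone, the lower bound $4t$ is a unitarity bound of superconformal quantum mechanics \cite{DS}, and the deformed Dolbeault operators that we use appear on resolutions of such cones in \cite{DZ}. Pairing $\pa$ with a quaternionic conjugate of $\db$ is an idea of Verbitsky \cite{Verbitsky}. The three closed $2$-forms are hyperholomorphic curvature forms of the kind studied in \cite{GN,Haydys}. Hodge theory with Gaussian weights is developed in \cite{BP}, and our use of linear growth and of cup products follows \cite{Gromov,JZ,Hitchin}. We do not know an earlier source for the flow argument of \S\ref{almost} or for the resulting uniform gap.

\begin{remark}
We do not reprove that the metric is QAC \cite[Theorem~1.2]{DR}. That result has independent interest, and is not needed here. Our only external inputs are the hyperk\"ahler quotient construction, the K\"ahler identities, Witten's formula, Poincar\'e duality and the basic Hodge theory of complete manifolds.
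\end{remark}

In \S\ref{quiver} we recall quiver varieties and show that the action on the level set is uniformly free. In \S\ref{potential} we compute the Hessian of $\phi$, after which the quotient construction plays no further role. The Bochner--Kodaira estimate is proved in \S\ref{witten}, and the term $\widehat S$ is dealt with in \S\ref{almost}. The theorems are deduced in \S\ref{cohomology}.

\section{Quiver varieties}\label{quiver}

Let $\bM$ be a Euclidean vector space with orthogonal complex structures $I_1,I_2,I_3=I_1I_2$, and put $I_0=\Id$. Let a compact Lie group $G$ act on $\bM$ by linear isometries commuting with the $I_a$. Fix an invariant inner product on its Lie algebra $\mf g$. The moment map $\mu=(\mu_1,\mu_2,\mu_3):\bM\to\bbR^3\otimes\mf g$ is given by
\[
\langle\mu_a(x),\xi\rangle=\tfrac12\langle I_a\xi x,x\rangle,\qquad \xi\in\mf g.
\]
The gradient of this function is $I_a\xi x$. Fix a $G$-invariant $\zeta\in\bbR^3\otimes\mf g$ and set $N=\mu^{-1}(\zeta)$. Since $\zeta_a$ is orthogonal to all brackets,
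\begin{equation}\label{gram}
\langle I_a\xi x,\eta x\rangle=\langle\mu_a(x)-\zeta_a,[\xi,\eta]\rangle,\qquad a=1,2,3.
\end{equation}
Hence, for $x\in N$, there is an orthogonal decomposition
\begin{equation}\label{split}
\bM=\cT_x\oplus\bigoplus_{a=0}^3I_a\mf g x,
\end{equation}
where $\cT_x$ is a quaternionic subspace. If $G$ acts freely on $N$, then $M=N/G$ is a complete hyperk\"ahler manifold with tangent spaces $\cT_x$ \cite{HKLR}. Its Levi-Civita connection is the Euclidean derivative followed by the orthogonal projection $\pi$ onto $\cT_x$.

For a quiver variety, one starts from a finite graph with vertices $1,\dots,r$ and Hermitian spaces $V_k,W_k$ at each vertex. Loops are allowed. Let $H$ be the set of oriented edges, in which each edge appears twice. Then
\[
\bM(\mathbf v,\mathbf w)=\bigoplus_{h\in H}\Hom(V_{\mathrm{out}(h)},V_{\mathrm{in}(h)})\oplus\bigoplus_{k=1}^r\bigl(\Hom(W_k,V_k)\oplus\Hom(V_k,W_k)\bigr),\qquad G=\prod_k\mathrm U(V_k),
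\]
where $\mathbf v$ and $\mathbf w$ are the dimension vectors. Elements are written $(B,i,j)$, and an orientation of the graph determines the quaternionic structure \cite{Nak94}. The parameter $\zeta$ is given by one vector $\zeta^{(k)}\in\bbR^3$ for each vertex, and the quotient is the \textbf{quiver variety} $\mf M_\zeta$. (The sign of $\zeta$, opposite to that in \cite{Nak94,DR}, is immaterial.) For the \textbf{reduced} quiver variety, one uses the invariant quaternionic subspace where $\tr B_h=0$ for all loops $h$.

Let $\mathbf A_{kl}$ be the number of elements of $H$ going from $k$ to $l$. The parameter $\zeta$ is \textbf{generic} if $\sum_k\theta_k\zeta^{(k)}\ne0$ for every nonzero $\theta\in\bbZ^r$ with $0\le\theta\le\mathbf v$ and ${}^t\theta(2\Id-\mathbf A)\theta\le2$. The next lemma is \cite[Theorem~2.8]{Nak94}. We recall the proof to show that loops do no harm.

\begin{lemma}\label{free}
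If $\zeta$ is generic, then $G$ acts freely on $N$. Thus Theorem~\ref{general} implies Theorem~\ref{main}.
\end{lemma}
\begin{proof}
Suppose that a nontrivial element of $G$ fixes $(B,i,j)\in N$. Its eigenspace for an eigenvalue other than $1$ is a graded subspace of $\bigoplus V_k$, preserved by all $B_h,B_h^\dagger$ and annihilated by all $i_k^\dagger,j_k$. Take a minimal nonzero subspace with these properties, of dimension vector $\theta$. The restriction $B'\in\bM(\theta,0)$ of $B$ solves the moment map equations. As scalars act trivially on $\bM(\theta,0)$, this gives $\sum\theta_k\zeta^{(k)}=0$. By minimality, only scalars stabilize $B'$. Counting dimensions in \eqref{split} gives $2\,{}^t\theta\mathbf A\theta\ge4({}^t\theta\theta-1)$, which contradicts genericity.
\end{proof}

We return to a general $G$. The following lemma is all that we need to know about $N$ at infinity.

\begin{lemma}\label{uniform}
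If $G$ acts freely on $N\neq\emptyset$, there is $c>0$ such that $|\xi x|\ge c|\xi|$ for all $x\in N$ and $\xi\in\mf g$.
\end{lemma}
\begin{proof}
Write $\bM^{\mf t}$ for the subspace annihilated by $\mf t\subset\mf g$. Among the abelian subalgebras $\mf t$ with $\zeta\in\overline{\mu(\bM^{\mf t})}$, which include $0$, choose one of maximal dimension. Let $\mf k$ be the orthogonal complement of $\mf t$ in its centralizer. For $x\in\bM^{\mf t}$, the element $\mu_a(x)$ commutes with $\mf t$ by equivariance, and is orthogonal to $\mf t$. So $\mu_a(x)\in\mf k$, and hence $\zeta_a\in\mf k$. We claim that for some $c,\delta>0$,
\begin{equation}\label{claim}
|\xi x|\ge c|\xi|\quad\text{whenever }\xi\in\mf k,\ x\in\bM^{\mf t},\ |\mu(x)-\zeta|\le\delta.
\end{equation}

If not, there are $x_j\in\bM^{\mf t}$ and unit vectors $\xi_j\in\mf k$ with $\mu(x_j)\to\zeta$ and $\xi_jx_j\to0$. After acting by the centralizer of $\mf t$ and passing to a subsequence, the $\xi_j$ lie in one maximal abelian subalgebra of $\mf k$ and converge to some $\xi$. Put $\mf t'=\mf t\oplus\bbR\xi$, and write $x_j=y_j+z_j$ according to the orthogonal splitting $\bM^{\mf t}=\bM^{\mf t'}\oplus W$. The $\xi_j$ preserve both summands and $\xi$ is invertible on $W$, so $z_j\to0$. Any $\eta$ commuting with $\mf t'$ also preserves both summands, so
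\[
\langle\mu_a(y_j)-\zeta_a,\eta\rangle=\langle\mu_a(x_j)-\zeta_a,\eta\rangle-\langle\mu_a(z_j),\eta\rangle\longrightarrow0.
\]
Since $\mu_a(y_j)-\zeta_a$ itself commutes with $\mf t'$, we get $\mu(y_j)\to\zeta$. This contradicts the maximality of $\mf t$ and proves \eqref{claim}.

It remains to show that $\mf t=0$. Consider $f=|\mu-\zeta|$ on $\bM^{\mf t}$. The gradient of $\frac12f^2$ is $\sum_aI_a\eta_ax$, where $\eta_a=\mu_a(x)-\zeta_a\in\mf k$. Where $f\le\delta$, its squared norm is at least $c^2f^2-Cf^3$, by \eqref{gram} and \eqref{claim}. After shrinking $\delta$, we therefore have $|\nabla f|\ge c/2$ wherever $0<f\le\delta$. As in Ekeland's variational principle, pick $x_0$ with $f(x_0)\le\delta$ and let $x$ minimize $f+\frac c4|\cdot-x_0|$ on $\bM^{\mf t}$. Then $f(x)\le\delta$, and $f(x)>0$ would give $|\nabla f(x)|\le c/4$. Hence $x\in N\cap\bM^{\mf t}$, and freeness forces $\mf t=0$.
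\end{proof}

\section{A potential on hyperk\"ahler quotients}\label{potential}

\begin{definition}\label{admissible}
Let $(M,g,I_1,I_2,I_3)$ be a complete hyperk\"ahler manifold. A smooth proper function $\phi:M\to[0,\infty)$, with gradient $X$, is an \textbf{admissible potential} if:
\begin{enumerate}
\item $\nabla X=\Id+S$ with $S=\sum_{a=1}^3I_aA_a$, where the $A_a$ are bounded skew-adjoint endomorphisms of $TM$ commuting with $I_1,I_2,I_3$;
\item the vector fields $A_aX$ and the function $2\phi-|X|^2$ are bounded.
\end{enumerate}
\end{definition}

\begin{proposition}\label{quotient}
On a quotient $M=N/G$ as in Theorem~\ref{general}, the function $\phi=\frac12|x|^2$ is an admissible potential.
\end{proposition}
\begin{proof}
The function is proper, and its gradient is represented by $X=\pi x$. Since $x\perp\mf gx$, the decomposition \eqref{split} gives
\[
X=x-\sum_{a=1}^3I_a\xi_ax
\]
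for smooth equivariant maps $\xi_a:N\to\mf g$. Pairing with $I_a\xi_ax$ and using Lemma~\ref{uniform}, we find
\[
|\xi_ax|^2=\langle x,I_a\xi_ax\rangle=2\langle\zeta_a,\xi_a\rangle\le 2c^{-1}|\zeta_a|\,|\xi_ax|.
\]
Thus $\xi_ax$ and $\xi_a$ are bounded, and so is $2\phi-|X|^2=\sum|\xi_ax|^2$.

Now differentiate $X$ in a direction $u\in\cT_x$. The terms where the derivative falls on $\xi_a$ lie in $I_a\mf gx$ and are killed by $\pi$. Therefore
\[
\nabla_uX=u+\sum_aI_aA_au,\qquad A_a=-\pi\xi_a|_{\cT_x}.
\]
These $A_a$ are bounded and skew-adjoint, and they commute with the $I_b$. Finally, $\pi\xi_ax=0$, so $A_aX=\pi\xi_a\sum_bI_b\xi_bx$ is bounded.
\end{proof}

From now on, $M$ is any complete hyperk\"ahler manifold of dimension $4n>0$ with an admissible potential; the case $n=0$ of the theorems is trivial. Forms are smooth, $\|\cdot\|$ is the $L^2$-norm, and $C$ denotes a constant that may change from line to line. The $I_b$ act on forms by pull-back. An endomorphism $R$ of $TM$ also induces a derivation $\widehat R$, which sends a $1$-form $\theta$ to $\theta\circ R$.

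Let $\omega_a=g(I_a\cdot,\cdot)$, let $L_a=\omega_a\wedge$, and let $\Lambda_a$ be the adjoint of $L_a$. The quaternion relations give
\begin{equation}\label{average}
\sum_{b=0}^3I_b^{-1}SI_b=0,
\end{equation}
and in particular $\tr S=0$.

\begin{lemma}\label{Fa}
The $2$-forms $F_a=g(A_a\cdot,\cdot)$ are closed, bounded and invariant under each $I_b$, and $\iota_XF_a$ is bounded. Moreover,
\begin{equation}\label{commutator}
\widehat S=\sum_{a=1}^3[\Lambda_a,F_a\wedge].
\end{equation}
\end{lemma}
\begin{proof}
Since $\nabla X$ is symmetric and $I_a\circ\nabla X+\nabla X\circ I_a=2I_a-2A_a$, we have $d\iota_X\omega_a=2(\omega_a-F_a)$. So $F_a$ is closed. The bounds and the invariance are immediate from Definition~\ref{admissible}.

For \eqref{commutator}, split a tangent space into orthogonal $I_a$-complex lines on which $A_a=\lambda_jI_a$. Let $p_j$ be the degree of a form along the $j$th line. Then $[F_a\wedge,\Lambda_a]=\sum_j\lambda_j(p_j-1)$, whereas $\widehat{I_aA_a}=-\sum_j\lambda_jp_j$. Also $\sum_j\lambda_j=0$, because $I_aA_a$ anticommutes with $I_b$ for $b\ne0,a$.
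\end{proof}

\section{An estimate for the Witten Laplacian}\label{witten}

We use the following standard facts on complete manifolds; see \cite{dR}. There are compactly supported cut-off functions $\chi_j\to1$ with $\sup|d\chi_j|\to0$, so that $\int d\eta=0$ when $\eta$ and $d\eta$ are integrable. The Laplacian $\Delta$ is essentially self-adjoint and its resolvent commutes with $d$. Its $L^2$-kernel consists of closed and coclosed forms. A closed $L^2$-form differs from its harmonic projection by an element of the $L^2$-closure of $d\Omega_c^*$. By the K\"ahler identities, $\Delta$ also commutes with $I_a$, $L_a$, $\Lambda_a$ and the decomposition into types.

For $t\in\bbR$, let $d_t=e^{-t\phi}de^{t\phi}=d+t\,d\phi\wedge$, with formal adjoint $d_t^*=d^*+t\iota_X$. Put
\[
E_t(v)=\|d_tv\|^2+\|d_t^*v\|^2,\qquad P_t(v)=\|dv\|^2+\|d^*v\|^2+t^2\bigl\||X|v\bigr\|^2.
\]
Witten's formula \cite{Witten} reads $\{d_t,d_t^*\}=\Delta+t^2|X|^2+t(2\widehat{\nabla X}-\tr\nabla X)$, where braces denote the anticommutator. For a compactly supported $k$-form, it gives
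\begin{equation}\label{wittenformula}
E_t(v)=P_t(v)+2t(k-2n)\|v\|^2+2t\langle\widehat Sv,v\rangle.
\end{equation}
Using the cut-offs, this extends to the space $\cD$ of forms for which $v$, $dv$, $d^*v$ and $|X|v$ are in $L^2$. Applying it to $\chi_jv$ also shows that $v\in\cD$ as soon as $v$, $d_tv$ and $d_t^*v$ are in $L^2$ for one $t\ne0$.

\begin{proposition}\label{oscillator}
If $v\in\cD$ has degree $k\ne2n$, then $P_t(v)\ge4t\|v\|^2$ for all $t>0$.
\end{proposition}
\begin{proof}
We may assume that $v$ has compact support. We work with complex forms and the complex structure $I_1$. Let $\pa_t=\pa+t\,\pa\phi\wedge$ and $\db_t=\db+t\,\db\phi\wedge$. Take a unitary frame $Z_j$ of $T^{1,0}M$, let $\iota_j$ be contraction with $Z_j$, and let $\varepsilon_j$ be its adjoint. Then $\pa=\sum\varepsilon_j\nabla_{Z_j}$ and $\pa^*=-\sum\iota_j\nabla_{\overline Z_j}$. Since $\{\pa,\pa^*\}=\frac12\Delta$, the Leibniz rule gives
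\[
\{\pa_t,\pa_t^*\}=\tfrac12(\Delta+t^2|X|^2)+t\sum_{j,l}g(\nabla_{Z_j}X,\overline Z_l)[\varepsilon_j,\iota_l]-\sqrt{-1}\,t\nabla_{I_1X}.
\]
The endomorphism $I_2A_2+I_3A_3$ exchanges $T^{1,0}M$ and $T^{0,1}M$, so it does not contribute to the sum. Let $T'$ and $T''$ be the derivations induced by $I_1A_1$ on the $(1,0)$ and the $(0,1)$ factors. On forms of type $(p,q)$, the identity above and its complex conjugate become
\begin{align*}
\{\pa_t,\pa_t^*\}&=\tfrac12(\Delta+t^2|X|^2)+2t(p-n)+2tT'-\sqrt{-1}\,t\nabla_{I_1X},\\
\{\db_t,\db_t^*\}&=\tfrac12(\Delta+t^2|X|^2)+2t(q-n)+2tT''+\sqrt{-1}\,t\nabla_{I_1X}.
\end{align*}
The action of $I_2$ on forms is unitary and parallel, commutes with $\Delta$, and exchanges $p$ and $q$. Also $I_2^{-1}T''I_2=-T'$, because $I_2$ anticommutes with $I_1A_1$. Hence
\[
0\le\{\pa_t,\pa_t^*\}+I_2^{-1}\{\db_t,\db_t^*\}I_2=\Delta+t^2|X|^2+4t(p-n).
\]
This holds for both signs of $t$. So $P_t(v)\ge4|t|\,|p-n|\,\|v\|^2$ for $v$ of type $(p,q)$, and by complex conjugation the same holds with $q$ in place of $p$. Different types are orthogonal for $P_t$, and $(p,q)\ne(n,n)$ when $k\ne2n$.
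\end{proof}

\section{A vanishing result for almost harmonic forms}\label{almost}

Since $|X|^2\le2\phi+C$ and $\phi$ is proper, the flow $\Phi_s$ of $X$ is complete. On average over the quaternionic structures, it acts on forms like a dilation, to first order in $s$.

\begin{lemma}\label{flow}
We have $|d\Phi_s|\le e^{C|s|}$ and $\|\Phi_s^*v\|\le e^{C|s|}\|v\|$ for all $s$. For $v\in L^2$ of degree $k$ and $0\le s\le1$,
\[
\frac14\sum_{b=0}^3\|\Phi_s^*I_bv\|^2\le e^{2(k-2n)s}(1+Cs^2)\|v\|^2.
\]
\end{lemma}
\begin{proof}
Fix $x\in M$. Trivialize $TM$ by parallel transport along $s\mapsto\Phi_s(x)$, so that the $I_b$ are constant. Then $d\Phi_s$ becomes a matrix $U_s$ with $\dot U_s=(\Id+S_s)U_s$ and $U_0=\Id$, where $S_s$ is the value of $S$ at $\Phi_s(x)$. As $S$ is bounded and traceless, $|U_s|\le e^{C|s|}$ and $\det U_s=e^{4ns}$. This proves the first two bounds. Moreover, uniformly in $x$,
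\[
U_s=e^s\bigl(\Id+\Sigma_s+O(s^2)\bigr),\qquad \Sigma_s=\int_0^sS_\sigma\,d\sigma=O(s).
\]
If $y$ is the value of $v$ at $\Phi_s(x)$, it follows that
\[
|\Phi_s^*I_bv|^2(x)=e^{2ks}\bigl(|y|^2+2\langle\widehat\Sigma_sI_by,I_by\rangle+O(s^2)|y|^2\bigr).
\]
By \eqref{average}, the middle term disappears when we sum over $b$. Integrating in $x$ produces the Jacobian factor $e^{-4ns}$.
\end{proof}

\begin{definition}
A sequence of forms $(v_j)$, bounded in $L^2$, is \textbf{almost closed} if $\|dv_j\|\to0$. It is \textbf{almost harmonic} if in addition $\|d^*v_j\|\to0$.
\end{definition}

The operators $\Phi_s^*$ preserve almost closed sequences. The operators $I_a$, $L_a$, $\Lambda_a$ and the Hodge star preserve almost harmonic sequences, since they are bounded and commute with $\Delta$.

\begin{proposition}\label{cup}
Let $F$ be one of the forms $F_a$. If $(v_j)$ and $(w_j)$ are almost closed sequences of degrees $k$ and $l$, with $k+l=4n-2$, then
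\[
\cB(v_j,w_j):=\int_MF\wedge v_j\wedge w_j\longrightarrow0.
\]
\end{proposition}
\begin{proof}
Let $\nu\ge0$ be the least constant such that
\begin{equation}\label{nu}
|\cB(v_j,w_j)|\le\nu\|v_j\|\|w_j\|+o(1)
\end{equation}
for all such pairs of sequences. It is finite because $F$ is bounded. We must show that $\nu=0$.

\emph{Step 1: it suffices to test \eqref{nu} on almost harmonic sequences.} For $\tau>0$, put $v'=(1+\tau\Delta)^{-1}v$. By the spectral theorem, $\|v'\|\le\|v\|$, $\|dv'\|\le\|dv\|$ and $\|d^*v'\|\le\tau^{-1/2}\|v\|$. Furthermore,
\[
v-v'=d(\tau d^*v')+\tau d^*dv',\qquad \|\tau d^*v'\|\le\sqrt\tau\,\|v\|,\qquad \|\tau d^*dv'\|\le\sqrt\tau\,\|dv\|.
\]
As $F$ is closed and bounded, Stokes' theorem gives
\[
|\cB(v-v',w)|\le C\sqrt\tau\,\bigl(\|v\|\|dw\|+\|dv\|\|w\|\bigr).
\]
Choose $\tau_j\to\infty$ with $\sqrt{\tau_j}\,(\|dv_j\|+\|dw_j\|)\to0$, and smooth first $v_j$ and then $w_j$ in this way. The new sequences are almost harmonic, their norms have not increased, and $\cB(v_j,w_j)$ has changed by $o(1)$.

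\emph{Step 2: the flow preserves $\cB$ asymptotically.} For fixed $s$, Cartan's formula gives
\[
\Phi_{-s}^*F-F=d\gamma_s,\qquad \gamma_s=-\int_0^s\Phi_{-\sigma}^*\iota_XF\,d\sigma.
\]
Both $\gamma_s$ and $d\gamma_s$ are bounded, by Lemmas~\ref{Fa} and~\ref{flow}. Hence, for almost closed sequences,
\[
\cB(\Phi_s^*v_j,\Phi_s^*w_j)-\cB(v_j,w_j)=\int_Md\gamma_s\wedge v_j\wedge w_j=\int_M\gamma_s\wedge d(v_j\wedge w_j)\longrightarrow0.
\]

\emph{Step 3: the flow improves the constant.} Let $(v_j)$ and $(w_j)$ be almost harmonic, and fix $0<s\le1$. Then $(I_bv_j)$ and $(I_bw_j)$ are almost closed. Also $\cB(I_bv_j,I_bw_j)=\cB(v_j,w_j)$, because $I_b$ fixes $F$ and the volume form. Step 2 and \eqref{nu} therefore give, for each $b$,
\[
|\cB(v_j,w_j)|\le\nu\,\|\Phi_s^*I_bv_j\|\,\|\Phi_s^*I_bw_j\|+o(1).
\]
Average over $b=0,\dots,3$ and apply the Cauchy--Schwarz inequality and Lemma~\ref{flow}. Since $k+l-4n=-2$,
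\[
|\cB(v_j,w_j)|\le\nu\,e^{-2s}(1+Cs^2)\|v_j\|\|w_j\|+o(1).
\]
By Step 1, $\nu\le e^{-2s}(1+Cs^2)\nu$. Taking $s$ small, we conclude that $\nu=0$.
\end{proof}

\begin{corollary}\label{Svanishes}
If $(v_j)$ is almost harmonic, then $\langle\widehat Sv_j,v_j\rangle\to0$.
\end{corollary}
\begin{proof}
By \eqref{commutator},
\[
\langle\widehat Sv_j,v_j\rangle=\sum_{a=1}^3\Bigl(\int_MF_a\wedge v_j\wedge *L_av_j-\int_MF_a\wedge\Lambda_av_j\wedge *v_j\Bigr),
\]
and Proposition~\ref{cup} applies to each term.
\end{proof}

\begin{corollary}\label{gap}
There is $t_0>0$ such that $E_t(v)\ge t\|v\|^2$ for all $0<t\le t_0$ and all $v\in\cD$ of degree $2n-1$.
\end{corollary}
\begin{proof}
Otherwise there are $t_j\to0^+$ and $v_j$ with $\|v_j\|=1$ and $E_{t_j}(v_j)<t_j$. By \eqref{wittenformula}, $P_{t_j}(v_j)\le Ct_j$, so $(v_j)$ is almost harmonic. Then \eqref{wittenformula}, Proposition~\ref{oscillator} and Corollary~\ref{Svanishes} give $E_{t_j}(v_j)\ge(4-2+o(1))t_j$, a contradiction.
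\end{proof}

\section{Reduced $L^2$-cohomology of quiver varieties}\label{cohomology}

The proper function $\phi$ has no critical points outside a compact set, so $H^*(M)$ and $H_c^*(M)$ are finite dimensional. We use Poincar\'e duality in the following form: a form is exact if and only if its integral against every closed compactly supported form vanishes. In particular, smooth forms in the $L^2$-closure of $d\Omega_c^*$ are exact. This explains the factorization \eqref{factor}, in which the first map is the harmonic projection.

To apply the spectral gap, we need primitives of moderate growth.

\begin{lemma}\label{primitive}
Let $K\subset M$ be compact and let $\beta_0$ be a form with $d\beta_0\in L^2$. There is a form $\beta$ such that $d\beta=d\beta_0$, $\beta=\beta_0$ on $K$, and $e^{-t\phi}\beta\in L^2$ for all $t>0$.
\end{lemma}
\begin{proof}
Choose $R>0$ such that $K\subset\{\phi\le R\}$ and $X\phi=|X|^2\ge\phi$ on $\{\phi\ge R\}$. Let $\chi$ be compactly supported and equal to $1$ near $\{\phi\le R\}$. The closed $L^2$-form $\alpha=d((1-\chi)\beta_0)$ is supported in $\{\phi\ge R\}$. Hence $\Phi_{-s}^*\alpha$ is supported in $\{\phi\ge Re^s\}$ for $s\ge0$. Set
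\[
\beta=\chi\beta_0+\int_0^\infty\iota_X\Phi_{-s}^*\alpha\,ds.
\]
On any compact set the integral is over a bounded interval, and by Cartan's formula its differential is $\alpha$. By Lemma~\ref{flow},
\[
\|e^{-t\phi}\iota_X\Phi_{-s}^*\alpha\|\le e^{Cs}\|\alpha\|\sup_{\phi\ge Re^s}|X|e^{-t\phi},
\]
which is integrable in $s$.
\end{proof}

\begin{proposition}\label{exact}
Let $\alpha\in L^2$ be an exact form of degree $2n$, let $0<t\le t_0$, and put $u=e^{-t\phi}\alpha$. Then $\sqrt t\,\|u\|\le\|d_t^*u\|$.
\end{proposition}
\begin{proof}
We may assume that $d_t^*u\in L^2$. By Lemma~\ref{primitive}, $u=d_tv$ for some $v\in L^2$. Subtracting from $v$ its projection onto the closure of $d_t\Omega_c^*$, we arrange that $d_t^*v=0$. The new $v$ is smooth by elliptic regularity, so it lies in $\cD$. Corollary~\ref{gap} gives $t\|v\|^2\le\|u\|^2$, and therefore
\[
\|u\|^2=\langle v,d_t^*u\rangle\le t^{-1/2}\|u\|\,\|d_t^*u\|.\qedhere
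\]
\end{proof}

We can now prove the conjecture in the form \eqref{VW}.

\begin{theorem}\label{image}
If $M$ has an admissible potential, then $\cH^k(M)=0$ for $k\ne2n$, and $\cH^*(M)\to H^*(M)$ is an isomorphism onto $\Im[H_c^*(M)\to H^*(M)]$.
\end{theorem}
\begin{proof}
Let $\alpha\in\cH^k(M)$ and $u_t=e^{-t\phi}\alpha\in\cD$. The functions $t|X|^2e^{-2t\phi}$ are uniformly bounded for $0<t\le1$ and tend to zero pointwise as $t\to0$. By dominated convergence,
\begin{equation}\label{limits}
\|u_t\|\longrightarrow\|\alpha\|,\qquad \sqrt t\,\bigl\||X|u_t\bigr\|\longrightarrow0.
\end{equation}
Since $\alpha$ is closed and coclosed, $du_t=-t\,d\phi\wedge u_t$ and $d^*u_t=t\iota_Xu_t$. Thus $P_t(u_t)=2t^2\||X|u_t\|^2$ and $d_t^*u_t=2t\iota_Xu_t$.

If $k\ne2n$, Proposition~\ref{oscillator} gives $2\|u_t\|^2\le t\||X|u_t\|^2$. If $k=2n$ and $\alpha$ is exact, Proposition~\ref{exact} gives $\|u_t\|\le2\sqrt t\,\||X|u_t\|$. In both cases $\alpha=0$ by \eqref{limits}. This proves the vanishing, and shows that the second map in \eqref{factor} is injective. In particular $\cH^*(M)$ is finite dimensional.

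Now suppose that $\alpha\in\cH^k(M)$ is orthogonal to the image of the first map in \eqref{factor}. Then it is orthogonal to every closed compactly supported form, so the harmonic form $*\alpha$ is exact. Hence $\alpha=0$, and the first map is onto.
\end{proof}

The original formulation requires one more fact, which for quiver varieties is usually quoted from \cite[Corollary~11.2]{Nak98}. It follows from the same estimates.

\begin{proposition}\label{intersection}
If $M$ has an admissible potential, then $H_c^{2n}(M)\to H^{2n}(M)$ is an isomorphism.
\end{proposition}
\begin{proof}
The two spaces have the same dimension, so it suffices to prove injectivity. Suppose that $z\in\Omega_c^{2n}$ is exact but represents a nonzero class in $H_c^{2n}(M)$. For $t>0$, let $u_t$ be the component of $e^{t\phi}z$ orthogonal to $d_{-t}\Omega_c^*$. Then $d_{-t}u_t=0$ and $d_{-t}^*u_t=0$, so $u_t$ is smooth and belongs to $\cD$.

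Put $\alpha_t=e^{-t\phi}u_t$. Since $e^{t\phi}(z-\alpha_t)$ lies in the closure of $e^{t\phi}d\Omega_c^*$,
\[
\int_M\alpha_t\wedge\gamma=\int_Mz\wedge\gamma\qquad\text{for every closed $\gamma$ with }e^{-t\phi}\gamma\in L^2.
\]
Taking $\gamma$ of compact support shows that $\alpha_t$ is exact. By Poincar\'e duality, some closed $\gamma$ has $\int z\wedge\gamma\ne0$, and by Lemma~\ref{primitive} we may assume that $e^{-t\phi}\gamma\in L^2$. Thus $u_t\ne0$, and we rescale so that $\|u_t\|=1$.

As $E_{-t}(u_t)=0$, formula \eqref{wittenformula} gives $P_t(u_t)=2t\langle\widehat Su_t,u_t\rangle$. So $u_t$ is almost harmonic along any sequence $t\to0$, and Corollary~\ref{Svanishes} yields $P_t(u_t)=o(t)$. Hence $t\||X|u_t\|^2\to0$. Since $2\phi\le|X|^2+C$, it follows that
\[
\|e^{-2t\phi}u_t\|^2\ge1-4t\int_M\phi|u_t|^2\longrightarrow1.
\]
On the other hand, $d_t^*(e^{-2t\phi}u_t)=4te^{-2t\phi}\iota_Xu_t$. Proposition~\ref{exact}, applied to $\alpha_t$, gives $\|e^{-2t\phi}u_t\|\le4\sqrt t\,\||X|u_t\|\to0$. This is a contradiction.
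\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{general}]
By Proposition~\ref{quotient}, the quotient has an admissible potential. Theorem~\ref{image} and Proposition~\ref{intersection} then give Theorem~\ref{general}, and Theorem~\ref{main} follows by Lemma~\ref{free}.
\end{proof}

\end{document}
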